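\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Conjugate points of all orders on an ellipsoid]{Conjugate points of all orders \\ in the geodesic problem on an ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jacobi's last geometric statement, proved by Itoh and Kiyohara, says that the first conjugate locus of a non-umbilic point of an ellipsoid has exactly four cusps. We prove the conjecture that the same holds for the $m$-th conjugate locus, for every $m$. On an ellipsoid of any dimension we describe the singularity of the exponential mapping at every conjugate point of a general point. We also show that every caustic by reflection of a non-focal point in an ellipse has exactly four cusps.
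\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a positive definite symmetric operator on $\R^{n+1}$, $n\ge 2$. The geodesic problem on the corresponding ellipsoid has the form
\begin{align*}
&x(t)\in Q=\{x\in\R^{n+1}\mid \la Mx,x\ra=1\},\\
&x(0)=p,\qquad x(t_1)=q,\qquad \int_0^{t_1}|x'|\,dt\to\min .
\end{align*}
Its extremals issuing from $p$ are described by the exponential mapping
$$
\Exp: C\times\R_+\to Q,\qquad \Exp(v,t)=\exp_p(tv),\qquad C=\{v\in T_pQ\mid |v|=1\}.
$$
If $(v,r)$ is a critical point of $\Exp$, then $r$ is a \emph{conjugate time} and $\Exp(v,r)$ is a \emph{conjugate point}.

For $n=2$ the conjugate times form a sequence $r_1(v)<r_2(v)<\cdots$. The closed curve $v\mapsto\Exp(v,r_m(v))$, $v\in C$, is the \emph{$m$-th conjugate locus} of $p$. We always count its singular points on the parameter circle $C$. The following assertion goes back to Jacobi's lectures~\cite{jacobi}; see also~\cite{arnold}.

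\begin{thm}[Itoh and Kiyohara~\cite{IK1}]\label{th:IK}
If $n=2$ and $p$ is not an umbilic, then the first conjugate locus of $p$ has exactly four cusps.
\end{thm}

Numerical experiments of Sinclair~\cite{sinclair} suggested that the later conjugate loci have four cusps as well. The question is recorded as open by Bor and Tabachnikov~\cite{BT}, and we know of no answer in the literature. Our first result settles it.

\begin{thm}\label{th:four}
Let $n=2$, and let $p$ be a non-umbilic point. For every $m\ge1$ the function $r_m$ has exactly four critical points. They are the unit principal vectors at $p$, and they are nondegenerate. The $m$-th conjugate locus has ordinary cusps at these four parameters and is regular at all others.
\end{thm}

For $n\ge3$ the best result known to us is also due to Itoh and Kiyohara~\cite{IK2}. They split the Jacobi equation into $n-1$ scalar equations and study the first zero of each. They find cuspidal edges and $D_4^+$ singularities on the first conjugate locus of a general point, and on the first $n-1$ loci if $Q$ is close to a sphere. We treat all conjugate points on all ellipsoids.

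To state the result we need some notation. Let $h(X,Y)=\la MX,Y\ra$ for $X,Y\in T_xQ$, and let $H$ be the symmetric operator of $h$ on $T_xQ$. It is a positive multiple of the shape operator. Denote its eigenvalues at $p$ by $\eta_1\le\dots\le\eta_n$. For a unit vector $v\in T_xQ$ define a symmetric operator $P=P(v)$ on $v^\perp\subset T_xQ$ by
\begin{equation}\label{P}
\la PX,Y\ra=h(X,Y)-\frac{h(X,v)\,h(Y,v)}{h(v,v)} .
\end{equation}
Suppose that the $\eta_i$ are distinct. We show in Section~\ref{sec:int} that the kernel $N$ of $d\Exp$ at a critical point $(v,r)$ is a sum of eigenspaces $N_\mu$ of $P(v)$. We call them the \emph{blocks} of $(v,r)$. Each block has one of three types:
\begin{align*}
&\text{type 1:} && \dim N_\mu=1,\quad \mu\notin\{\eta_1,\dots,\eta_n\},\\
&\text{type 2:} && \dim N_\mu=1,\quad \mu\in\{\eta_1,\dots,\eta_n\},\\
&\text{type 3:} && \dim N_\mu=2 .
\end{align*}
The mapping $\exp_p$ is Lagrangian. Hence a critical point has a \emph{generating function} $f$, a function germ on $N$ whose definition is recalled in Section~\ref{sec:gen}.

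\begin{thm}\label{th:all}
Let $n\ge2$, and let the principal curvatures at $p$ be distinct. Let $(v,r)$ be any critical point of $\Exp$, with $n_i$ blocks of type $i$.
\begin{enumerate}
\item[$1)$] In suitable linear coordinates on $N$,
\begin{equation}\label{normal}
f=\sum_{i=1}^{n_1}a_i^3+\sum_{j=1}^{n_2}\pm z_j^4+\sum_{l=1}^{n_3}b_l(b_l^2+c_l^2)+\cdots .
\end{equation}
Here $a_i,b_l,c_l$ have weight $1/3$, the $z_j$ have weight $1/4$, and the dots denote terms of weight greater than $1$. In particular, $f$ has an isolated critical point with Milnor number $2^{n_1}3^{n_2}4^{n_3}$.
\item[$2)$] If there is only one block, then $\exp_p$ has at $rv$ the stable Lagrangian singularity $A_2$, $A_3$ or $D_4^+$, according as the block has type $1$, $2$ or $3$.
\end{enumerate}
\end{thm}

Several blocks do occur, so the list $A_2$, $A_3$, $D_4^+$ does not suffice for later conjugate points (Remark~\ref{rem:E6}).

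Bor and Tabachnikov~\cite{BT} also conjectured a billiard version of Theorem~\ref{th:four}. Bor, Spivakovsky and Tabachnikov~\cite{BST} proved it for a circle. For an ellipse they located four cusps, but did not exclude others.

\begin{thm}\label{th:bill}
Let $O$ be a point inside an ellipse, other than a focus. For every $m\ge1$, the envelope in the projective plane of the rays from $O$ after $m$ reflections has exactly four singular points, and all of them are ordinary cusps.
\end{thm}

The proofs resemble an argument in the work of Ardentov and Sachkov on the Engel group~\cite{AS}. They determine the sign of a Jacobian by dividing its coefficients by comparison functions, so that the derivative of each quotient is visibly nonnegative, typically a square. Their first comparison function is made of the functions that define the Maxwell sets of the reflection symmetries. A similar identity holds here one order higher, for the derivative of the Jacobian along its kernel. Our comparison function vanishes only at fixed points of reflections of $C$, and the derivative of the quotient is a square for all $t>0$. This is why conjugate points of all orders can be treated at once.

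The integrals of the geodesic flow used below are those of Joachimsthal and Chasles; see~\cite{moser}. Cusps of conjugate loci were studied through the second variation of geodesics by Waters~\cite{waters}.

Sections~\ref{sec:int} and~\ref{sec:gen} are preparatory, and the main formula is obtained in Section~\ref{sec:var}. Theorems~\ref{th:four}, \ref{th:all} and~\ref{th:bill} are proved in Sections~\ref{sec:2}, \ref{sec:n} and~\ref{sec:bill}. Section~\ref{sec:curved} extends the first two to spherical and hyperbolic ellipsoids. Theorem~\ref{th:IK} is not used.

\section{Conjugate time and integrals of the geodesic flow}\label{sec:int}

A prime denotes the (covariant) derivative along a geodesic. The symbol $\delta$ denotes the derivative at $\eps=0$ with respect to a parameter $\eps$.

\subsection{Integrals and their variations}
Put $\nu=Mx$ and $\rho=|\nu|^2$. Let $\ell=\frac12\,d\log\rho$, that is, $\ell(X)=\la MX,\nu\ra/\rho$. The ambient derivative of tangent fields is $D_XY=\nabla_XY-h(X,Y)\nu/\rho$. Since $M$ is constant, this gives
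\begin{equation}\label{nablah}
(\nabla_Xh)(Y,Z)=-h(X,Y)\,\ell(Z)-h(X,Z)\,\ell(Y).
\end{equation}
For a unit tangent vector $v$ define three positive numbers and a vector $G\in v^\perp$:
$$
\beta=h(v,v),\qquad \Lambda=\beta/\rho,\qquad J=\beta\rho,\qquad Hv=\beta\,(v+G).
$$
For $X\perp v$ put $\bar X=X-\la G,X\ra v$. Then
\begin{equation}\label{bar}
h(\bar X,v)=0,\qquad H\bar X=PX,\qquad \la PX,X\ra=h(\bar X,\bar X).
\end{equation}
By the Gauss equation and~\eqref{P}, the equation of normal Jacobi fields is
\begin{equation}\label{jacobi}
Y''+\Lambda PY=0 .
\end{equation}

\begin{lem}\label{lem:int}
\begin{enumerate}
\item[$1)$] Along a unit speed geodesic, $J$ is constant, $P$ is parallel, and $G$ is a Jacobi field.
\item[$2)$] Let a family of unit speed geodesics have a normal variation field $Y$, and let $\omega=\la G,Y\ra$. Then
\begin{equation}\label{dLambda}
\delta\Lambda=2\Lambda\omega'+\Lambda'\omega .
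\end{equation}
\item[$3)$] Let $v(\eps)\in C$ and $X(\eps)\perp v(\eps)$, with $\delta v=\zeta$ and $\delta X=-\la X,\zeta\ra v$. Then
\begin{equation}\label{dP}
\delta\la PX,X\ra=-2\la G,X\ra\la PX,\zeta\ra .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Take any curve $(x(\eps),v(\eps))$ in the unit tangent bundle. Let $\delta x=Y$, and let $Z$ be the covariant derivative of $v$. Let $X\perp v$ be a field along the curve with covariant derivative $-\la X,Z\ra v$. The covariant derivative of $\bar X$ equals $-\la G,X\ra Z$ modulo $v$. So \eqref{nablah} and~\eqref{bar} give
\begin{align}
\delta\la PX,X\ra&=-2\la PX,Y\ra\,\ell(\bar X)-2\la G,X\ra\la PX,Z\ra,\label{v1}\\
\delta\log J&=2\ell(Y)-2\ell(v)\,h(Y,v)/\beta+2\la G,Z\ra.\label{v2}
\end{align}
For $Y=0$, formula~\eqref{v1} is item 3). For $Y=v$, $Z=0$ both right-hand sides vanish, so $P$ is parallel and $J$ is constant.

Let $X\perp v$ be parallel along a geodesic. By~\eqref{nablah},
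$$
h(X,v)'=-h(X,v)\ell(v)-\beta\ell(X),\qquad \beta'=-2\beta\ell(v).
$$
Since $\la G,X\ra=h(X,v)/\beta$, it follows that
\begin{equation}\label{ell}
\ell(X)=\ell(v)\la G,X\ra-\la G',X\ra .
\end{equation}
Hence, for a family as in item 2), formula~\eqref{v2} becomes
$$
\delta\log J=2\la G,Y'\ra-2\la G',Y\ra .
$$
The left-hand side does not depend on $t$. Differentiating in $t$, we get $\la G''+\Lambda PG,Y\ra=0$ for all normal Jacobi fields $Y$. Thus $G$ is a Jacobi field.

Finally, $\Lambda=J/\rho^2$. Therefore $\Lambda'=-4\ell(v)\Lambda$, and by~\eqref{ell}
$$
\delta\Lambda=\Lambda\bigl(\delta\log J-4\ell(Y)\bigr)
=\Lambda\bigl(2\la G,Y'\ra+2\la G',Y\ra-4\ell(v)\la G,Y\ra\bigr).
$$
This is~\eqref{dLambda}.
\end{proof}

\subsection{Factorization of the Jacobian}
Let $\mu_1(v)\le\dots\le\mu_{n-1}(v)$ be the eigenvalues of $P(v)$, $v\in C$. Since $|\bar X|\ge|X|$, formula~\eqref{bar} gives $\mu_1\ge\eta_1>0$. Let $\f(t;\mu,v)$ be the solution of
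\begin{equation}\label{hill}
\f''+\mu\Lambda\f=0,\qquad \f(0)=0,\quad \f'(0)=1,
\end{equation}
where $\Lambda$ is taken along the geodesic $\Exp(v,t)$. It is smooth in all arguments and entire in $\mu$.

By~\eqref{jacobi} and Lemma~\ref{lem:int}, the Jacobi field with $Y(0)=0$, $Y'(0)=\xi\perp v$ is the parallel translate of $\f(t;P(v),v)\,\xi$. Thus the Jacobian of $\Exp$ in orthonormal frames equals
$$
\pm\prod_{j=1}^{n-1}\f(t;\mu_j(v),v).
$$
The function $\Lambda$ has a positive lower bound, so the $j$-th factor has infinitely many positive zeros
$$
r_{j,1}(v)<r_{j,2}(v)<\cdots .
$$
These zeros are simple. Hence $r_{j,m}$ is continuous on $C$, and it is smooth wherever $\mu_j$ is a simple eigenvalue. The kernel of $d\Exp$ at $(v,r)$ is
$$
N=\bigoplus N_\mu\subset v^\perp,\qquad N_\mu=\ker(P(v)-\mu),
$$
where the sum is over the eigenvalues $\mu$ with $\f(r;\mu,v)=0$. We write $\xi_\mu$ for the orthogonal projection of $\xi$ to $N_\mu$.

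\subsection{Reflections}
In this subsection the $\eta_i$ are distinct, and $e_i$ are the corresponding unit eigenvectors of $H$ at $p$. The reflections of $C$ in the hyperplanes $e_i^\perp$ commute with $H$, so they preserve all the integrals $\mu_j$.

Near a point where $\mu_j$ is simple, choose a smooth unit eigenvector $E_j(v)\in v^\perp$. We regard $E_j$ as a vector field on $C$ and put
$$
g_j(v)=\la G,E_j\ra .
$$
This will be our comparison function. The next lemma shows that it vanishes only at fixed points of the reflections.

\begin{lem}\label{lem:types}
Let $\mu$ be an eigenvalue of $P(v)$ with eigenspace $N_\mu$.
\begin{enumerate}
\item[$1)$] We have $\dim N_\mu\le2$. If $\dim N_\mu=2$, then $G_\mu\ne0$.
\item[$2)$] Let $\mu=\mu_j$ be simple. Then $g_j(v)=0$ if and only if $\mu=\eta_i$ for some $i$. In this case $E_j=\pm e_i$, and the derivative $E_jg_j$ is nonzero at $v$.
\end{enumerate}
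\end{lem}

\begin{proof}
For $X\in N_\mu$, formula~\eqref{bar} reads
\begin{equation}\label{eig}
(H-\mu)X=\la G,X\ra Hv .
\end{equation}
So $N_\mu\cap G^\perp\subset\ker(H-\mu)$, and the latter space has dimension at most one. This proves item 1). It also shows that $g_j=0$ implies $\mu=\eta_i$ and $E_j=\pm e_i$ for some $i$.

Conversely, let $\mu=\eta_i$ and suppose that $g_j\ne0$. Take $X=E_j$ in~\eqref{eig} and multiply by $e_i$. We get $\la v,e_i\ra=0$. Then $\la G,e_i\ra=0$ and $Pe_i=\mu e_i$. Hence $E_j=\pm e_i$ and $g_j=0$, a contradiction.

Now let $g_j(v)=0$, and let $\delta$ be the derivative along $E_j$. By~\eqref{dP}, $\delta\mu_j=-2\mu_jg_j=0$. Differentiating~\eqref{eig} with $X=E_j$, we obtain
$$
(H-\mu)\,\delta E_j=(\delta g_j)\,Hv .
$$
If $\delta g_j=0$, then $\delta E_j$ is a multiple of $E_j$. This is impossible, since $\la\delta E_j,v\ra=-\la E_j,\delta v\ra=-1$.
\end{proof}

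\section{Conjugate points and generating families}\label{sec:gen}

We recall here the facts on Lagrangian singularities that will be needed. They can be found in~\cite[Chapters 8, 12, 19, 21]{AGV}.

Fix a critical point $(v,r)$ of $\Exp$, with kernel $N$ and image $q$. Put $\gamma_w(t)=\exp_p(tw)$. The mapping $w\mapsto(\gamma_w(r),\gamma_w'(r))$ embeds $T_pQ$ as a Lagrangian submanifold $L\subset TQ\cong T^*Q$. The projection of $L$ to $Q$ is $w\mapsto\exp_p(rw)$. Near $w=v$ one has
$$
L=\{(x,F_x(u,x))\mid F_u(u,x)=0\}
$$
for a \emph{generating family} $F(u,x)$, $u\in\R^{\dim N}$, $x\in Q$. The point $w=v$ corresponds to $(0,q)$. At this point $F=0$, $F_{uu}=0$, and $F_{ux}$ has rank $\dim N$.

We regard $u$ and $x$ as functions of $w$, and identify $N$ with $\R^{\dim N}$ by means of $du$. The \emph{generating function} is $f(u)=F(u,q)$. We use two standard results.

\begin{enumerate}
\item[(F1)] If $1$ and the functions $F_{x_i}(u,q)$ span the local algebra of $f$ (the quotient of the algebra of germs by the ideal of partial derivatives of $f$), then the Lagrangian germ is stable. It has type $A_2$, $A_3$, $D_4^+$ if the lowest order part of $f$ is $a^3$, $\pm z^4$, $b(b^2+c^2)$ respectively.
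\item[(F2)] Let $f_0$ be quasihomogeneous of weight $1$, with an isolated critical point. Adding terms of weight greater than $1$ leaves the critical point isolated and does not change its Milnor number.
\end{enumerate}

We connect $F$ with Jacobi fields as follows. For $\xi\in T_pQ$ let $Y_\xi$ be the Jacobi field along $\gamma_w$ with $Y_\xi(0)=0$, $Y'_\xi(0)=\xi$. Then $Y_\xi(r)=dx(\xi)$. Consider the symmetric form
$$
\sigma_w(\xi_1,\xi_2)=\la Y_{\xi_1}(r),Y'_{\xi_2}(r)\ra .
$$
Differentiate the equalities $\gamma'_w(r)=F_x$ and $F_u=0$ with respect to $w$. The first gives
$$
\sigma_w(\xi_1,\xi_2)=\nabla_x^2F\bigl(dx(\xi_1),dx(\xi_2)\bigr)+F_{xu}\bigl(dx(\xi_1),du(\xi_2)\bigr),
$$
and the second gives $F_{ux}\,dx=-F_{uu}\,du$. Therefore
\begin{equation}\label{sigmaF}
\sigma_w(\xi_1,\xi_2)=-F_{uu}\bigl(du(\xi_1),du(\xi_2)\bigr)+O\bigl(|Y_{\xi_1}(r)|\,|Y_{\xi_2}(r)|\bigr),
\end{equation}
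uniformly for $w$ near $v$.

\section{Variation of conjugate time}\label{sec:var}

In this section $p$ is arbitrary and $(v,r)$ is a critical point of $\Exp$. For each block $N_\mu$ put
$$
I_\mu=\mu\int_0^r\Lambda\,\f(t;\mu,v)^2\,dt>0 .
$$
The vector $G$ without an argument is taken at $t=0$.

\subsection{Auxiliary lemmas}

\begin{lem}\label{lem:sturm}
Let $\f''+U\f=0$, $\f(0)=0$, $\f'(0)=1$, where $U$ depends smoothly on $\eps$. If $\f(r)=0$ for $\eps=0$, then
$$
\f'(r)\,\delta\f(r)=\int_0^r\delta U\,\f^2\,dt .
$$
\end{lem}

\begin{proof}
Integrate the identity $(\f'\,\delta\f-\f\,\delta\f')'=\delta U\,\f^2$.
\end{proof}

\begin{lem}\label{lem:key}
Let $v(\eps)\in C$ and $\delta v=\zeta\in N$. Let $N_\mu$ be a block and $\f=\f(t;\mu,v)$. Then
$$
\mu\int_0^r\delta\Lambda\,\f^2\,dt=-I_\mu\la G,\zeta_\mu\ra .
$$
\end{lem}

\begin{proof}
Take a parallel orthonormal frame of eigenvectors of $P$. Let $y_i(t)$ and $G_i(t)$ be the components of $Y_\zeta(t)$ and $G(t)$ in this frame. By Lemma~\ref{lem:int}, both satisfy $y''+\mu_i\Lambda y=0$. Moreover $y_i(0)=y_i(r)=0$, because $\zeta\in N$. Introduce the Wronskians
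$$
A_i=G_i'\f-G_i\f',\qquad B_i=y_i'\f-y_i\f' .
$$
Formula~\eqref{dLambda} with $\omega=\sum G_iy_i$ gives
\begin{equation}\label{point}
\delta\Lambda\,\f^2-(\Lambda\omega\f^2)'=\Lambda(\omega'\f^2-2\omega\f\f')=\sum_i\Lambda\f\,(y_iA_i+G_iB_i).
\end{equation}
The term $(\Lambda\omega\f^2)'$ has zero integral over $[0,r]$. Further,
$$
A_i'=(\mu-\mu_i)\Lambda G_i\f,\qquad B_i'=(\mu-\mu_i)\Lambda y_i\f .
$$

1) Let $\mu_i\ne\mu$. The $i$-th summand in~\eqref{point} equals $(A_iB_i)'/(\mu-\mu_i)$. Its integral is zero, since $B_i(0)=B_i(r)=0$.

2) Let $\mu_i=\mu$. Then $y_i=\zeta_i\f$, $B_i\equiv0$ and $A_i\equiv-G_i(0)$. The $i$-th summand equals $-G_i(0)\zeta_i\Lambda\f^2$.

It remains to sum over $i$.
\end{proof}

\subsection{Evaluation of the derivative}

\begin{proposition}\label{prop:main}
Let $\zeta,\xi\in N$. Let $v(\eps)\in C$ and $\xi(\eps)\perp v(\eps)$ be smooth, with $v(0)=v$, $\delta v=\zeta$, $\xi(0)=\xi$. Then, for fixed $r$,
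\begin{equation}\label{cubic}
\delta\bigl[\sigma_{v(\eps)}(\xi(\eps),\xi(\eps))\bigr]
=-\sum_\mu I_\mu\Bigl(2\la G,\xi_\mu\ra\la\xi_\mu,\zeta_\mu\ra+\la G,\zeta_\mu\ra|\xi_\mu|^2\Bigr),
\end{equation}
where the sum is over the blocks.
\end{proposition}

\begin{proof}
Since $\sigma_v(\xi,\cdot)=0$, the left-hand side does not depend on the extension $\xi(\eps)$. Identify the spaces $v(\eps)^\perp$ isometrically by the equation $dX/d\eps=-\la X,dv/d\eps\ra v$, and take $\xi(\eps)$ constant under this identification. We have
$$
\sigma_v(\xi,\xi)=\la\Psi(P(v),v)\xi,\xi\ra,\qquad \Psi(\mu,v)=\f(r;\mu,v)\,\f'(r;\mu,v).
$$
We differentiate in the two arguments of $\Psi$ separately.

Expand $\Psi$ in powers of $\mu$. We see that the variation of $P$ contributes
$$
\sum_{\mu}\Psi_\mu(\mu,v)\la\delta P\,\xi_\mu,\xi_\mu\ra+\sum_{\mu\ne\tilde\mu}\frac{\Psi(\mu,v)-\Psi(\tilde\mu,v)}{\mu-\tilde\mu}\la\delta P\,\xi_\mu,\xi_{\tilde\mu}\ra ,
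$$
where $\Psi_\mu=\partial\Psi/\partial\mu$. The second sum vanishes, because $\Psi(\mu,v)=0$ for every block. In the first sum, $\Psi_\mu=I_\mu/\mu$ by Lemma~\ref{lem:sturm}, and
$$
\la\delta P\,\xi_\mu,\xi_\mu\ra=-2\mu\la G,\xi_\mu\ra\la\xi_\mu,\zeta_\mu\ra
$$
by~\eqref{dP}. This gives the first term of~\eqref{cubic}.

By Lemmas~\ref{lem:sturm} and~\ref{lem:key}, the derivative of $\Psi(\mu,v(\eps))$ for fixed $\mu$ equals $-I_\mu\la G,\zeta_\mu\ra$. This gives the second term.
\end{proof}

\begin{cor}\label{cor:r}
Let $\mu=\mu_j(v)$ be a simple eigenvalue, let $m\ge1$, and put $r=r_{j,m}(v)$. Then
\begin{equation}\label{Er}
E_j\,r_{j,m}=\frac{3I_\mu}{\f'(r;\mu,v)^2}\;g_j .
\end{equation}
\end{cor}

\begin{proof}
Keep $r$ fixed, and consider near $v$ the function $\chi_j=\f(r;\mu_j(\cdot),\cdot)$ on $C$. We have $\sigma(E_j,E_j)=\chi_j\,\f'(r)$. Formula~\eqref{cubic} with $\zeta=\xi=E_j$ gives $\f'(r)\,E_j\chi_j=-3I_\mu g_j$ at $v$. By the implicit function theorem, $E_jr_{j,m}=-E_j\chi_j/\f'(r)$.
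\end{proof}

\begin{remark}
The resemblance to the comparison argument of~\cite{AS} can be seen here directly. Let $\delta$ be the derivative along $E_j$, let $\f=\f(t;\mu_j(v),v)$, and put
$$
D(t)=\f\,\delta\f'-\f'\,\delta\f+\mu_j\Lambda\omega\f^2 .
$$
At $t=r_{j,m}$ we have $D=\f'^2\,E_jr_{j,m}$. If $g_j\ne0$, then \eqref{dP} and~\eqref{point} give
$$
D(0)=0,\qquad (D/g_j)'=3\mu_j\Lambda\f^2 .
$$
Thus $D$ has the sign of $g_j$ on the whole half-line $t>0$.
\end{remark}

\section{Conjugate loci for $n=2$}\label{sec:2}

\begin{proof}[Proof of Theorem~\ref{th:four}]
We have $\eta_1<\eta_2$. Let $v=e_1\cos\theta+e_2\sin\theta$. The operator $P$ has one eigenvalue $\mu$, and by~\eqref{jacobi} the product $\mu\Lambda$ is the Gaussian curvature $K$. Further,
$$
E_1=\frac{\partial}{\partial\theta},\qquad \beta=\eta_1\cos^2\theta+\eta_2\sin^2\theta,\qquad g_1=\frac{(\eta_2-\eta_1)\sin2\theta}{2\beta}.
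$$
So~\eqref{Er} takes the form
\begin{equation}\label{r2}
\frac{dr_m}{d\theta}=\frac{3(\eta_2-\eta_1)}{2\beta\,\f'(r_m)^2}\left(\int_0^{r_m}K\f^2\,dt\right)\sin2\theta .
\end{equation}
The coefficient of $\sin2\theta$ is smooth and positive. Hence $r_m$ has nondegenerate minima at $\theta=0,\pi$, nondegenerate maxima at $\theta=\pm\pi/2$, and no other critical points.

Let $c(\theta)=\Exp(v,r_m(\theta))$, and let $T(\theta)$ be the unit velocity of the geodesic at this point. A dot will denote $d/d\theta$. The Jacobi field $Y=\partial\Exp/\partial\theta$ vanishes at $t=r_m$, so $\dot c=\dot r_mT$. Thus $c$ is regular except at the four critical points of $r_m$.

At a critical point we have, in any chart, $\dot T=Y'(r_m)$ and
$$
\ddot c=\ddot r_mT,\qquad \dddot c=\dddot r_mT+2\ddot r_mY'(r_m).
$$
Here $\ddot r_m\neq0$, and $Y'(r_m)$ is nonzero and orthogonal to $T$. So $\ddot c$ and $\dddot c$ are linearly independent, and the point is an ordinary cusp.
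\end{proof}

\section{Singularities of the exponential mapping for arbitrary $n$}\label{sec:n}

In this section the $\eta_i$ are distinct, and we prove Theorem~\ref{th:all}. Denote by $d^3f$ and $d^4f$ the derivatives of $f$ at $0$, regarded as symmetric multilinear forms on $N$. Let $Z\subset N$ be the sum of the blocks of type 2.

\subsection{Terms of degree three}

\begin{lem}\label{lem:3}
The cubic part of $f$ equals
$\frac12\sum_\mu I_\mu\la G,u_\mu\ra|u_\mu|^2$. In particular, $d^3f$ vanishes whenever one of its arguments lies in $Z$.
\end{lem}

\begin{proof}
Take $v(\eps)$ and $\xi(\eps)$ as in Proposition~\ref{prop:main}, with $\zeta=\xi\in N$. Along this curve
$$
x=q+O(\eps^2),\quad u=\eps\xi+O(\eps^2),\quad du(\xi(\eps))=\xi+O(\eps),\quad Y_{\xi(\eps)}(r)=O(\eps).
$$
By~\eqref{sigmaF},
$$
\sigma_{v(\eps)}(\xi(\eps),\xi(\eps))=-\eps\,d^3f(\xi,\xi,\xi)+O(\eps^2).
$$
Comparison with~\eqref{cubic} gives $d^3f(\xi,\xi,\xi)=3\sum I_\mu\la G,\xi_\mu\ra|\xi_\mu|^2$. For a block of type 2 we have $G_\mu=0$ by Lemma~\ref{lem:types}, which proves the last assertion.
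\end{proof}

\subsection{Terms of degree four}
In this subsection the indices $i,j$ refer to the blocks of type 2, so that the vectors $E_j$ form a basis of $Z$.

\begin{lem}\label{lem:4}
For $z=\sum z_jE_j\in Z$ we have $d^4f(z,z,z,z)=\sum k_jz_j^4$, where all $k_j\ne0$.
\end{lem}

\begin{proof}
Let $v(\eps)$ be the integral curve through $v$ of the vector field $\sum z_jE_j$ on $C$, with constant $z_j$. Put $\chi_j(\eps)=\f(r;\mu_j(v(\eps)),v(\eps))$. Along this curve
\begin{equation}\label{diag}
|Y_{E_j}(r)|=|\chi_j|,\qquad \sigma(E_j,E_j)=\chi_j\,\f'(r),\qquad \sigma(E_i,E_j)=0\quad(i\ne j).
\end{equation}
Since $g_j(v)=0$, formula~\eqref{cubic} shows that $\chi_j=O(\eps^2)$. Hence $dx/d\eps=\sum z_jY_{E_j}(r)=O(\eps^2)$, and
$$
x=q+O(\eps^3),\qquad u=\eps z+O(\eps^2),\qquad du(E_j)=E_j(v)+O(\eps).
$$
By Lemma~\ref{lem:3}, $d^3f(u,du(E_i),du(E_j))=O(\eps^4)$. Taylor's formula for $F_{uu}$ and~\eqref{sigmaF} now give
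\begin{equation}\label{quartic}
\sigma_{v(\eps)}(E_i,E_j)=-\frac{\eps^2}2\,d^4f(z,z,E_i,E_j)+O(\eps^3).
\end{equation}

For $i\ne j$ the left-hand side is zero. So all mixed second derivatives of the quartic form $d^4f(z,z,z,z)$ on $Z$ vanish identically, and this form equals $\sum k_jz_j^4$.

Now take $z=E_j$. By Corollary~\ref{cor:r} and Lemma~\ref{lem:types}, we have $E_jr_{j,m}=0$ and $E_jE_jr_{j,m}\ne0$ at $v$, where $m$ is defined by $r=r_{j,m}(v)$. The zeros of $\f$ in $t$ are simple, so $\chi_j(\eps)$ is a nonvanishing multiple of $r-r_{j,m}(v(\eps))$. Hence $\chi_j$ vanishes exactly to second order. By~\eqref{diag} and~\eqref{quartic}, $k_j\ne0$.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem~\ref{th:all}]
1) By Lemma~\ref{lem:types}, $G_\mu\neq0$ for blocks of types 1 and 3. After a rotation and a dilation in each such block, its term in Lemma~\ref{lem:3} becomes $a^3$ or $b(b^2+c^2)$.

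The Taylor series of $f$ starts in degree three. The only monomials of degree at least four and of weight at most $1$ are the quartic monomials in the $z_j$. So Lemma~\ref{lem:4} gives~\eqref{normal}, after a rescaling of the $z_j$.

The functions $a^3$, $z^4$, $b(b^2+c^2)$ have Milnor numbers $2$, $3$, $4$. Milnor numbers multiply under sums in separate variables, and it remains to apply (F2).

2) Let $N=N_\mu$. In each of the three cases the ideal of partial derivatives of $f$ contains all germs of order three, and the local algebra is spanned by $1$, the linear functions and $|u|^2$. For type 3 this holds because $b^2+c^2$, $3b^2+c^2$ and $2bc$ form a basis of quadratic forms. Since $F_{ux}$ has rank $\dim N$, the linear parts of the functions $F_{x_i}(u,q)$ span all linear functions. By (F1), it suffices to obtain the class of $|u|^2$ as a linear combination of $1$ and these functions.

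Consider the radial curve $w=(1+\eps)v$, and let $(\delta u,\delta x)$ be its velocity. For $\xi\in N$, the corresponding Jacobi field along $\gamma_w$ is $Y_\xi((1+\eps)t)/(1+\eps)$, where $Y_\xi$ is taken along $\gamma_v$. Its value at $t=r$ is $O(\eps)$, and
$$
\sigma_w(\xi,\xi)=\eps\,r\f'(r)^2|\xi|^2+O(\eps^2).
$$
Put $\Theta(u)=F_x(u,q)\,\delta x+f_u(u)\,\delta u$. The differential of $\Theta$ at $0$ vanishes, because $F_u=0$ along the curve. The Hessian of $\Theta$ at $0$ is the derivative of $F_{uu}$ along the curve. So~\eqref{sigmaF} gives
$$
\Theta(u)=\Theta(0)-\tfrac12\,r\f'(r)^2|u|^2+O(|u|^3).
$$
The term $f_u\,\delta u$ is zero in the local algebra, and the required combination is found.
\end{proof}

\begin{cor}
If the principal curvatures at $p$ are distinct, then for any $q\in Q$ and $R>0$ only finitely many geodesics of length at most $R$ join $p$ to $q$.
\end{cor}

\begin{proof}
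Near a critical point of $\exp_p$ with image $q$, the points of $\exp_p^{-1}(q)$ correspond to the critical points of $f$. By Theorem~\ref{th:all}, the closed set $\exp_p^{-1}(q)$ is therefore discrete.
\end{proof}

\begin{remark}\label{rem:E6}
Critical points with several blocks exist already for $n=3$. Let $M=\operatorname{diag}(1,1,2,9)$ and $p=(1,0,0,0)$. Then $(\eta_1,\eta_2,\eta_3)=(1,2,9)$. For $v=e_1\cos\theta+e_3\sin\theta$ the eigenvalues of $P$ are $2$ and $9/(\cos^2\theta+9\sin^2\theta)$. They coincide at one value $\theta_0\in(0,\pi/2)$, and there $r_{2,2}>r_{2,1}=r_{1,1}$.

For $\theta=0$ the geodesic is a unit circle and $\Lambda=1$, so $r_{2,2}=2\pi/3<\pi/\sqrt2=r_{1,1}$. Hence $r_{2,2}=r_{1,1}$ for some $\theta\in(0,\theta_0)$. At this point $\mu_1=2$ and $2<\mu_2<9$. Thus $f=a^3\pm z^4+\cdots$ has type $E_6$.
\end{remark}

\begin{remark}
The cusps can also be located. Let $(v,r)$ have a block of type 2 with eigenvalue $\mu=\mu_j=\eta_i$. The function $\la G(t),E_j(t)\ra$, with $E_j(t)$ parallel, solves the differential equation in~\eqref{hill} and vanishes at $0$. So it vanishes at $r$. By~\eqref{eig}, $\mu$ is an eigenvalue of $H$ at $q$ as well as at $p$.

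Suppose that $\mu$ is not an eigenvalue of $M$. Then a $\mu$-eigenvector of $H$ at $x$ is proportional to $(M-\mu)^{-1}Mx$, and its orthogonality to $Mx$ means that $\la(M^{-1}-\mu^{-1})^{-1}x,x\ra=1$. Thus, for every $m$, the conjugate point $q$ lies on a confocal quadric through $p$.
\end{remark}

\section{Ellipsoids in spaces of constant curvature}\label{sec:curved}

Let $k=\pm1$. Equip the space of pairs $\hat x=(x,x_*)\in\R^{n+1}\times\R$ with the quadratic form $|x|^2+kx_*^2$. The hypersurface $|x|^2+kx_*^2=k$, $x_*>0$, is a hemisphere or the hyperbolic space. An ellipsoid $Q$ in it is given by $\la Mx,x\ra=x_*^2$, where $M$ and $M+k$ are positive definite. Define $h$, $\nu$ and all the related objects as before, with the operator $\hat M=M\oplus(-k)$ in place of $M$.

\begin{proposition}\label{prop:curved}
Theorems~$\ref{th:four}$ and~$\ref{th:all}$ hold for these ellipsoids.
\end{proposition}

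\begin{proof}
A nonzero tangent vector $\hat X=(X,X_*)$ satisfies $x_*X_*=\la Mx,X\ra$ and is not proportional to $\hat x$. By the Cauchy--Schwarz inequality, $h(\hat X,\hat X)=\la MX,X\ra-X_*^2>0$. Also
$$
h(\hat X,\hat X)+k\la\hat X,\hat X\ra=\la(M+k)X,X\ra>0 .
$$
Hence all $\mu_j>\max(0,-k)$.

The ambient derivative $D_XY$ acquires the term $-k\la X,Y\ra\hat x$. It does not change~\eqref{nablah}, since $\hat M\hat x$ is normal to $Q$. The Jacobi equation becomes $Y''+(k+\Lambda P)Y=0$, and the coefficient in~\eqref{hill} becomes $k+\mu\Lambda$. The constant $k$ does not enter any variation, and it cancels from the derivatives of the Wronskians. So Lemmas~\ref{lem:int}--\ref{lem:4} and formulas~\eqref{cubic}, \eqref{Er} are unchanged. In~\eqref{r2}, $K$ is replaced by $K-k=\mu\Lambda>0$.

It remains to check that $\f(t;\mu_j,v)$ has infinitely many zeros. Along a geodesic $x_*''+(k-k\Lambda)x_*=0$. Therefore $y=\f/x_*$ satisfies
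$$
(x_*^2y')'+(\mu_j+k)\Lambda x_*^2\,y=0 .
$$
Since $Q$ is compact, both coefficients lie between positive constants. By Sturm's theorem, $y$ has infinitely many zeros.
\end{proof}

\section{Caustics by reflection in an ellipse}\label{sec:bill}

Describe an oriented line in the plane by its direction $v=(\cos\alpha,\sin\alpha)$ and by the number $y=\la x,v^\perp\ra$. Here $x$ is any point of the line and $v^\perp=(-\sin\alpha,\cos\alpha)$. For a family of lines with parameter $\theta$, put $\lambda=(\cos\alpha,\sin\alpha,y)$ and
$$
W=\det(\lambda,\dot\lambda,\ddot\lambda)=\dot\alpha^3y+\dot\alpha\ddot y-\dot y\ddot\alpha .
$$
This function does not depend on the choice of the origin.

A regular family is locally a graph $(s,w(s))$ in an affine chart of the dual projective plane, and $W$ is a nonvanishing multiple of $w_{ss}$. The envelope is the dual curve $(w_s,\,sw_s-w)$, whose velocity is $w_{ss}\cdot(1,s)$. So the envelope is regular where $W\ne0$, and it has an ordinary cusp at a simple zero of $W$.

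\begin{lem}\label{lem:refl}
Let a family of rays be reflected in a counterclockwise oriented oval with arc length $s$ and curvature $\kappa>0$. Let $s(\theta)$ be the point of reflection, and let $\psi(\theta)\in(0,\pi)$ be the angle from the tangent to the outgoing ray. Then
$$
W_{\mathrm{out}}-W_{\mathrm{in}}=2\kappa\,\dot s^2\sin\psi\;\frac{d}{d\theta}\log\frac{\kappa}{\sin^3\psi}.
$$
\end{lem}

\begin{proof}
Let $\tau$ be the angle of the tangent, so that $\dot\tau=\kappa\dot s$. For the outgoing rays $\alpha=\tau+\psi$. Fix a value of $\theta$ and put the origin at the corresponding point of reflection. At this value
$$
y=0,\qquad \dot y=-\dot s\sin\psi,\qquad \ddot y=-\ddot s\sin\psi+(\dot\tau-2\dot\alpha)\dot s\cos\psi .
$$
Therefore
$$
W_{\mathrm{out}}=-(\dot\tau^2+3\dot\tau\dot\psi+2\dot\psi^2)\,\dot s\cos\psi+(\dot\kappa\dot s^2+\dot s\ddot\psi-\ddot s\dot\psi)\sin\psi .
$$
The value $W_{\mathrm{in}}$ is obtained by replacing $\psi$ with $-\psi$. The difference equals $2\dot s^2(\dot\kappa\sin\psi-3\kappa\dot\psi\cos\psi)$.
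\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bill}]
Let the ellipse be $\la Mx,x\ra=1$. For a chord through $x$ with unit direction $v$, define $J>0$ by
$$
J^2=\la Mx,v\ra^2+\la Mv,v\ra\bigl(1-\la Mx,x\ra\bigr).
$$
This number does not depend on the point $x$ of the chord. At an endpoint it equals $|Mx|\sin\psi$, so it is preserved by reflections. Since $\kappa=\det M/|Mx|^3$, we have $\kappa/\sin^3\psi=\det M/J^3$ at every reflection.

Let $\theta$ be the direction of a ray from $O$. The billiard mapping is a diffeomorphism of the space of oriented chords, so the family of rays remains regular after each reflection. Before the first reflection $W=0$. By Lemma~\ref{lem:refl}, after $m$ reflections
$$
W=-6\,\frac{\dot J}{J}\sum_{i=1}^m\kappa_i\,\dot s_i^2\sin\psi_i .
$$
Again the quotient by a comparison function is a sum of squares. The sum is positive, since $\dot s_1\ne0$.

Taking $x=O$, we see that $J^2$ is a positive definite quadratic form in $(\cos\theta,\sin\theta)$. Let $M=\operatorname{diag}(1/a_1,1/a_2)$ and $O=(x_1,x_2)$. The matrix of this form is
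$$
\frac1{a_1a_2}\begin{pmatrix}a_2-x_2^2&x_1x_2\\ x_1x_2&a_1-x_1^2\end{pmatrix}.
$$
It is scalar only if $O$ is a focus. Otherwise $\dot J$ has exactly four zeros, all simple, and the same is true of $W$.
\end{proof}

\section{Conclusion}

Theorems~\ref{th:four} and~\ref{th:all} both follow from formula~\eqref{cubic}. It expresses the variation of the Jacobian along its kernel as an explicit function of the initial velocity times the integral of a square, and it holds at conjugate times of every order. Lemma~\ref{lem:refl} is its discrete counterpart and gives Theorem~\ref{th:bill}.

Two questions are left open. We have not described the self-intersections of the conjugate loci. Also, at a point with several blocks we have found the principal part of the generating function, but not the terms of higher weight, which may carry moduli.

\end{document}
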